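\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{On Coding Radii of the Critical Ising Model:\\ Lower Bounds, and Finite Mean Above Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far a finitary coding of the critical Ising model on $\Z^d$ must look into its i.i.d.\ input to produce one spin. We prove that a coding with finite expected radius exists if and only if $d\ge5$. The radius $R$ of every coding satisfies $\bP[R>n]\ge cn^{-1/8}$ for $d=2$, and $\bP[R>n]\ge cn^{-d/4}$ for $d\ge4$, and $\E[R^{d/4}]=\infty$ for all $d\ge 2$. The classical monotone coupling is therefore optimal up to a constant in dimension two, and up to a power of $\log n$ in dimension four. For $d\ge5$ it is not optimal: we construct a coding whose tail is smaller, by a power of $n$, than the influence of boundary conditions at distance $n$.
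\end{abstract}

\section{Introduction}
Suppose that each site of $\Z^d$, $d\ge2$, carries an independent random variable, and that we wish to turn this input into an exact sample of the critical Ising model by a rule that commutes with translations. The rule is a \emph{finitary coding} if the spin at the origin is determined by the input within some almost surely finite distance $R$, the coding radius. By the work of \citet{BS} and the continuity of the phase transition, such codings exist, and all of them have $\E[R^d]=\infty$. We ask how light the tail of $R$ can be.

Two general bounds are known. For every coding, $\bP[R>n]$ is at least a constant times the correlation of two spins at distance $2n+1$. For the codings built from monotone couplings, $\bP[R>n]$ is controlled by $m_n$, the magnetization at the center of a box of radius $n$ with plus boundary conditions. These bounds differ by a power of $n$ in every dimension where their exponents are known.

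Consider two examples. In the plane, they place the best tail between $n^{-1/4}$ and $n^{-1/8}$. For $d\ge5$, they place it between $n^{2-d}$ and $n^{-1}$, so they do not even decide whether $\E[R]$ can be finite. One might expect $m_n$ to be the answer in all dimensions, since a sampler that has read only a box seems obliged to allow for every configuration outside it. We show that $m_n$ gives the right exponent for $d=2$ and $d=4$, and the wrong one for every $d\ge5$.

\paragraph*{Contributions} Our results are the following.
\begin{enumerate}
\item Every coding has $\bP[R>n]\ge cn^{-1/8}$ if $d=2$, and $\bP[R>n]\ge cn^{-d/4}$ if $d\ge4$. The second bound also holds for $d=3$ along a sequence of $n$ (Theorem~\ref{th:lower}). In particular, the conclusion $\E[R^d]=\infty$ improves to $\E[R^{d/4}]=\infty$.
\item These bounds are attained up to a constant for $d=2$, and up to a factor $(\log n)^{5/2}$ for $d=4$ (Proposition~\ref{prop:mono}). The optimal tail exponents in these dimensions are thus $1/8$ and $1$.
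\item For $d\ge5$, where $m_n$ has order $1/n$, we construct a coding with $\bP[R>n]\le Cn^{-1-1/(400d)}$ (Theorem~\ref{th:upper}). Hence a finite expected radius is possible exactly when $d\ge5$ (Corollary~\ref{cor:main}).
\end{enumerate}

\paragraph*{Limitations} We do not find the optimal exponent for $d=3$ or for $d\ge5$. In the latter case we only show that it lies in $(1,d/4]$. Our codings use continuous inputs, and we do not require them to commute with rotations or reflections.

\paragraph*{Paper outline} Section~\ref{sec:prelim} contains the definitions, the estimates that we take from the literature, and related work. The lower bounds are in Section~\ref{sec:lower} and the codings in Section~\ref{sec:upper}. Section~\ref{sec:conc} concludes. The appendices prove the lemmas that are only stated in the main text.

\section{Preliminaries: setup and background}\label{sec:prelim}
Let $\mu_V^\xi$ be the nearest-neighbor Ising measure at the critical inverse temperature $\beta_c$ on a finite set $V\subset\Z^d$, with boundary condition $\xi$. As $V\uparrow\Z^d$, these measures converge to a limit $\mu$ that does not depend on $\xi$ \citep{Yang,AF,ADS}. With $\Lambda_n(x):=x+\{-n,\dots,n\}^d$ and $\Lambda_n:=\Lambda_n(0)$, put
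\[ G(y,z):=\mu[\sigma_y\sigma_z],\qquad m_n:=\mu^+_{\Lambda_n}[\sigma_0]. \]

A \emph{coding} consists of an i.i.d.\ field $X=(X_x)_{x\in\Z^d}$ with values in a standard Borel space, and a measurable translation-equivariant map $X\mapsto Y$ such that $Y$ has law $\mu$. Its radius $R_x$ at $x$ is the least $n$ for which the conditional law of $Y_x$ given $X|_{\Lambda_n(x)}$ is a point mass. We write $R=R_0$, and call the coding \emph{finitary} if $R<\infty$ almost surely.

\paragraph*{Critical estimates} We use the FKG and Griffiths inequalities freely, along with the following results.
\begin{enumerate}
\item[(K1)] For $d=2$, $G(y,z)$ is comparable to $(1+|y-z|)^{-1/4}$, and $m_n\le Cn^{-1/8}$ \citep{MW,DHN}.
\item[(K2)] For $d\ge3$, $G(y,z)\le C(1+|y-z|)^{2-d}$. This is the pointwise form of the infrared bound of \citet{FSS}.
\item[(K3)] For $d\ge5$, the two-point function at inverse temperature $\beta_c-t$ is at most $C(1+|y-z|)^{2-d}e^{-c\sqrt t\,|y-z|}$ \citep[\S1.2]{DP}.
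\item[(K4)] For $d\ge5$, $c/n\le m_n\le C/n$. For $d=4$ and $n\ge2$, $m_n\le C(\log n)^{5/2}/n$ \citep{EGPS}.
\item[(K5)] Let $\mu_h$ be the Gibbs measure at $\beta_c$ in a constant field $h\ge0$. The function $h\mapsto\mu_h[\sigma_0]$ is continuous and vanishes at $0$, by uniqueness of the Gibbs measure. It is at least $ch^{1/3}$ for $h\le1$ \citep{ABF}.
\end{enumerate}

\paragraph*{Influence, concentration and dilution} For $S\subset\Z^d$, let $G^S(y,z)$ be the two-point function at $\beta_c$, with free boundary conditions, after the sites of $S\setminus\{y,z\}$ are deleted from $\Z^d$. It decreases in $S$ and is at most $G(y,z)$. \citet[Theorem 1.1]{DSS} show that, in a finite ferromagnet, the influence of one spin on another is largest when there is no external field. We need two consequences.

\begin{lemma}[Ding, Song and Sun]\label{lem:dss}
Let $V$ be finite and $y\in V$. If $\xi$ and $\xi'$ differ only at $z\notin V$, then
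\[ \big|\mu_V^\xi[\sigma_y]-\mu_V^{\xi'}[\sigma_y]\big|\le2G^{V^c}(y,z). \]
Moreover, for the model on $V$ at $\beta_c$ with arbitrary external fields, $\operatorname{Cov}(\sigma_y,\sigma_{y'})\le G(y,y')$ for all $y'\in V$.
\end{lemma}

The next two lemmas are proved in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:conc}
Let $\nu$ be a finite-volume Ising measure at $\beta_c$ with arbitrary external fields, or a weak limit of such measures. Let $f$ be a function of the spins in a finite set $A$ that changes by at most $2u_a$ when the spin at $a$ is flipped. Put $v:=\sum_{a,b\in A}u_aG(a,b)u_b$. Then, for all $s>0$,
\[ \nu\big[\,|f-\nu[f]|>s\sqrt v\,\big]\le2e^{-s^2/6}. \]
\end{lemma}

\begin{lemma}\label{lem:dilute}
Let $d\ge5$, and let $S$ contain the sites of $\Z^d$ independently, each with probability at least $t\in(0,1/2]$. Then
\[ \E\big[G^S(y,z)\big]\le C(1+|y-z|)^{2-d}e^{-c\sqrt t\,|y-z|},\qquad\text{and hence}\qquad\sum_z\E\big[G^S(y,z)\big]\le \frac Ct. \]
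\end{lemma}

\paragraph*{Related work} \citet{BS} proved that the plus state of the Ising model has a finitary coding exactly when the Gibbs measure is unique. Their construction uses coupling from the past, and their obstruction builds on the large deviation estimates of \citet{MS}. Below $\beta_c$ the radius can be given exponential tails, and \citet{Spinka} obtained stretched-exponential tails from a finite-valued input. \citet{HS} treated general monotone models, bounding the tail of $R$ by the influence of boundary conditions.

Polynomial tails have received attention more recently. \citet{CGT} relate moments of the coding volume to Gaussian concentration and ask about the polynomial regime. \citet{Faipeur} constructs codings with polynomial tails for long-range Ising models, and discusses both bounds mentioned in our introduction. We know of no earlier result that determines the optimal tail for the critical model in any dimension, or that improves on $m_n$ there.

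Several of our tools have earlier sources. Lemma~\ref{lem:entropy} is a quantitative form of the obstruction of Marton and Shields, and is close in spirit to the entropy bounds on one-arm exponents of \citet{DM}. Sampling a monotone measure site by site is a standard device; see \citet{DRT} and \citet{HS}. Tracking the conditional probability of a bad event against increasing thresholds comes from algorithms for the Lov\'asz local lemma \citep{Beck,FG}. Covering rare local events by independent marks is the theme of \citet{LSS}.

\paragraph*{Notation} We write $|\cdot|$ for the supremum norm and for cardinality, $\partial V$ for the outer vertex boundary of $V$, and $\nu[\cdot]$ for both probability and expectation under $\nu$. The Kullback--Leibler divergence is $\KL$, and $\sgn(0):=+1$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line.

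\section{Lower bounds for arbitrary codings}\label{sec:lower}

\begin{theorem}\label{th:lower}
For any coding of $\mu$, the tail $p(n):=\bP[R>n]$ satisfies the following.
\begin{enumerate}
\item If $d=2$, then $p(n)\ge cn^{-1/8}$ for all $n\ge1$.
\item If $d=3$, then $\limsup_{n\to\infty}n^{3/4}p(n)>0$.
\item If $d\ge4$, then $p(n)\ge cn^{-d/4}$ for all $n\ge1$.
\end{enumerate}
In particular, $\E[R^{d/4}]=\infty$ for every $d\ge2$.
\end{theorem}

The proof compares $Y$ with a finitely dependent field that lies above it. Fix $n$, and let $\bar Y_x:=Y_x$ if $R_x\le n$, and $\bar Y_x:=+1$ otherwise. Then $\bar Y_x$ is almost surely a function of $X|_{\Lambda_n(x)}$. Tile $\Z^d$ by translates of $\Lambda_n$, called blocks, and let $M_i$ and $\bar M_i$ be the averages of $Y$ and $\bar Y$ over block $i$. We have
\begin{equation}\label{eq:envelope}
M_i\le\bar M_i,\qquad\E[\bar M_i-M_i]\le2p(n).
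\end{equation}
Split the blocks into $2^d$ classes by the parities of their coordinates. Blocks in one class have disjoint $n$-neighborhoods, so the $\bar M_i$ in one class are independent.

Let $\bar\sigma_n$ be the average spin in $\Lambda_n$, and put $s_n^2:=\mu[\bar\sigma_n^2]$. Lemma~\ref{lem:conc} applies to $\bar\sigma_n$ with $v=s_n^2$, and gives
\begin{equation}\label{eq:fourth}
\mu_h\big[(\bar\sigma_n-\mu_h[\sigma_0])^4\big]\le Cs_n^4\qquad\text{for all }h\ge0.
\end{equation}

\subsection{Typical fluctuations}
The first lemma says that, unless $p(n)$ is large, block averages must shrink at the rate of the central limit theorem.

\begin{lemma}\label{lem:variance}
If $2n'+1=N(2n+1)$ for an odd integer $N$, then $s_{n'}\le Cp(n)+CN^{-d/2}s_n$.
\end{lemma}
\begin{proof}
The box $\Lambda_{n'}$ is a union of $N^d$ blocks. For each of them, use fresh randomness to draw $M_i^*$ from the conditional law of $M_i$ given $\bar M_i$. Then $(M_i^*,\bar M_i)$ has the law of $(M_i,\bar M_i)$, so $\E|M_i-M_i^*|\le4p(n)$ by \eqref{eq:envelope}. The $M_i^*$ are centered, have variance $s_n^2$, and are independent within each class. Therefore
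\[ \mu\big[|\bar\sigma_{n'}|\big]\le4p(n)+2^dN^{-d/2}s_n. \]
By \eqref{eq:fourth} and H\"older's inequality, $s_{n'}\le C\mu[|\bar\sigma_{n'}|]$.
\end{proof}

\subsection{Large deviations}
The second lemma is a change of measure. A weak field shifts the magnetization by $u$ at an entropy cost of $O(u^4)$ per site. For a finitely dependent field, a visible shift costs a fixed amount per block.

\begin{lemma}\label{lem:entropy}
For every $a>0$ there is $c_a>0$, depending only on $a$ and $d$, such that $s_n\le a|\Lambda_n|^{-1/4}$ implies $p(n)\ge c_a|\Lambda_n|^{-1/4}$.
\end{lemma}
\begin{proof}
For a small $\kappa>0$, put $u:=\kappa|\Lambda_n|^{-1/4}$ and $T:=\kappa^{-1/2}|\Lambda_n|^{-1/4}\ge2u$. By (K5), there is $h\le Cu^3$ with $\mu_h[\sigma_0]=u$. Let $f(w):=\max\{-T,\min\{w,T\}\}$. Since $f(w)\ge w-(w-u)^4/(T-u)^3$, inequality \eqref{eq:fourth} gives
\begin{equation}\label{eq:shift}
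\mu_h[f(\bar\sigma_n)]\ge u-Cs_n^4/T^3\ge\big(\kappa-Ca^4\kappa^{3/2}\big)|\Lambda_n|^{-1/4}.
\end{equation}

Let $\Lambda$ be a cube made of $b$ blocks, and let $F$ be the sum over these blocks of $f(\text{block average})/T$. The function $f$ is odd, increasing and $1$-Lipschitz. So \eqref{eq:envelope} gives $F(Y)\le F(\bar Y)$ and $\E[f(\bar M_i)]\le2p(n)$. Apply H\"older's inequality across the classes and Hoeffding's lemma within each class. For $\lambda>0$, this yields
\[ \log\mu\big[e^{\lambda F}\big]\le b\big(2\lambda p(n)/T+2^{d-1}\lambda^2\big). \]
The restrictions of $\mu_h$ and $\mu$ to $\Lambda$ are within a factor $e^{C|\partial\Lambda|}$ of the corresponding free-boundary measures. The ratio of those two measures is at most $\exp(h\sum_{x\in\Lambda}\sigma_x)$. Hence
\[ \KL(\mu_h|_\Lambda,\mu|_\Lambda)\le hu|\Lambda|+C|\partial\Lambda|\le C\kappa^4b+C|\partial\Lambda|. \]
Insert both bounds in the entropy inequality $\lambda\mu_h[F]\le\KL(\mu_h|_\Lambda,\mu|_\Lambda)+\log\mu[e^{\lambda F}]$. Taking $\lambda=\kappa^2$ and $b\to\infty$, we obtain
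\[ \mu_h[f(\bar\sigma_n)]\le2p(n)+C\kappa^2T=2p(n)+C\kappa^{3/2}|\Lambda_n|^{-1/4}. \]
Comparing with \eqref{eq:shift} proves the lemma, once $\kappa$ is small in terms of $a$ and $d$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:lower}}
\begin{proof}
For $d=2$, (K1) shows that $s_n$ is comparable to $n^{-1/8}$. Lemma~\ref{lem:variance} then gives $Cp(n)\ge(cN^{-1/8}-CN^{-1})n^{-1/8}$, and we take $N$ large.

For $d\ge4$, (K2) gives $s_n\le Cn^{-(d-2)/2}\le Cn^{-d/4}$, so Lemma~\ref{lem:entropy} applies.

For $d=3$, suppose that $n^{3/4}p(n)\to0$. Fix a large odd $N$, define $n_i$ by $2n_i+1=N^i$, and put $a_i:=N^{3i/4}s_{n_i}$. Lemma~\ref{lem:variance} gives $a_{i+1}\le a_i/2+o(1)$, so the $a_i$ are bounded. By Lemma~\ref{lem:entropy}, $n_i^{3/4}p(n_i)$ is then bounded away from zero, a contradiction.

Finally, $\E[R^{d/4}]<\infty$ would imply $n^{d/4}p(n)\to0$, which is false in all three cases.
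\end{proof}

\section{Upper bounds: optimal codings, and finite mean for $d\ge5$}\label{sec:upper}

\subsection{The monotone coding}\label{sec:mono}
We recall the monotone construction in the form that we need later. Let $\prec$ be a total order on $\Z^d$, and let $(U_y)$ be i.i.d.\ and uniform on $[-1,1]$. For a finite set $V\ni y$, let $H^\pm_{V,y}(\sigma)$ be the mean of the spin at $y$ under $\mu_V^\pm$, given that the spins on $\{z\in V:z\prec y\}$ agree with $\sigma$. By the FKG inequality and the Markov property, these functions are increasing, and
\begin{equation}\label{eq:H}
H^-_{V,y}\le H^+_{V',y}\le H^+_{V,y}\qquad\text{whenever }y\in V\subset V'.
\end{equation}
Define $Y^{V,\pm}$ on $V$, in the order $\prec$, by $Y_y^{V,\pm}:=\sgn(H^\pm_{V,y}(Y^{V,\pm})-U_y)$. It has law $\mu_V^\pm$. By \eqref{eq:H} and induction along $\prec$, $Y_y^{V,+}$ decreases in $V$. So $Y:=\lim_{V\uparrow\Z^d}Y^{V,+}$ exists and has law $\mu$. For all large $V'$ we have $Y=Y^{V',+}$ on $V$, and then \eqref{eq:H} gives
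\begin{equation}\label{eq:star}
\sgn\big(H^-_{V,y}(Y)-U_y\big)\le Y_y\le\sgn\big(H^+_{V,y}(Y)-U_y\big)\qquad\text{for every finite }V\ni y.
\end{equation}

\begin{proposition}\label{prop:mono}
There is a coding with $\bP[R>n]\le m_n$ for all $n$. Hence Theorem~\ref{th:lower} is sharp up to a constant for $d=2$, and up to a factor $C(\log n)^{5/2}$ for $d=4$.
\end{proposition}
\begin{proof}
Take $X=U$ and the lexicographic order, which is translation invariant. By \eqref{eq:star} and induction, $Y^{V,-}\le Y\le Y^{V,+}$ on $V=\Lambda_n$. The two outer fields differ at the origin with probability $m_n$. Now use (K1) and (K4).
\end{proof}

\subsection{A better coding above four dimensions}

\begin{theorem}\label{th:upper}
For every $d\ge5$, there is a coding of $\mu$ with $\bP[R>n]\le Cn^{-1-1/(400d)}$ for all $n\ge1$.
\end{theorem}

\begin{corollary}\label{cor:main}
The critical Ising model on $\Z^d$, $d\ge2$, has a finitary coding with $\E[R]<\infty$ if and only if $d\ge5$.
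\end{corollary}

The corollary is immediate from Theorems~\ref{th:lower} and~\ref{th:upper}. Before proving Theorem~\ref{th:upper}, we describe the idea informally. Suppose that a random set of density $t$ is sampled first. Its spins screen the others, so that the remaining sampling has range about $t^{-1/2}$. A typical site is at distance $t^{-1/d}$ from this set, and typical early spins change its conditional mean by about $t^{1-2/d}$. For $d\ge5$ this is much smaller than $t^{1/2}$, the influence of a boundary at distance $t^{-1/2}$. One can therefore guess $Y_0$ very accurately without knowing the early spins.

A coding must be certain, however, and the early spins may be atypical for reasons that lie outside the box that was read. We deal with this by changing how the noise is generated. The input will contain sparse independent marks, and the noise will be allowed to behave atypically only where marks are present, while keeping exactly its original law. A site that sees no mark can then trust its guess.

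\paragraph*{Scales and noise} Put $\gamma:=1/(300d)$ and $\theta:=1/100$, and fix an integer $K\ge4$ with $\gamma(1+\gamma)^{K-4}\ge d+1$. Let $L_0$ be an integer that is sufficiently large in terms of $d$, and define
\[ L_{k+1}:=\lceil L_k^{1+\gamma}\rceil,\qquad t_0:=1,\qquad t_k:=L_k^{-39/20}\ \ (k\ge1),\qquad\varepsilon_k:=\exp\big(-L_k^{2\theta}/7\big). \]
The noise is a list of independent i.i.d.\ fields
\begin{equation}\label{eq:list}
\omega^0,\ U^0,\ \omega^1,\ U^1,\ \dots,
\end{equation}
where $\omega_y^k$ is Bernoulli with mean $t_{k+1}/t_k$, and $U^k_y$ is uniform on $[-1,1]$. Let $S_0:=\Z^d$ and $S_{k+1}:=\{y\in S_k:\omega^k_y=1\}$. Then $S_k$ is an i.i.d.\ set of density $t_k$.

\paragraph*{Screening} For $k\ge1$, call $x$ \emph{$k$-screened} if, with $V=\Lambda_{L_k}(x)$,
\[ \sum_{y\in\Lambda_{L_{k-1}}(x)}\ \sum_{z\in\partial V}G^{S_k\cup V^c}(y,z)\le\varepsilon_k/2. \]
This depends only on $S_k\cap V$. By Lemma~\ref{lem:dilute}, the sum has mean at most $CL_k^{2d}\exp(-cL_k^{1/40})$. Since $2\theta<1/40$, Markov's inequality gives
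\begin{equation}\label{eq:unscreened}
\bP[x\text{ is not $k$-screened}]\le\varepsilon_k.
\end{equation}

Suppose that $x$ is $k$-screened and $S_k\cap V\subset S\subset V$, and fix the spins on $S$. Flip the boundary spins of $V$ one at a time. Lemma~\ref{lem:dss} and a monotone coupling show that the marginals of $\mu_V^+[\,\cdot\mid\sigma_S]$ and $\mu_V^-[\,\cdot\mid\sigma_S]$ on $\Lambda_{L_{k-1}}(x)$ are within $\varepsilon_k/2$ in total variation. For $V'\supset V$, the measure $\mu^+_{V'}[\,\cdot\mid\sigma_S]$ dominates $\mu_V^-[\,\cdot\mid\sigma_S]$. Hence every increasing event $\cF$ that depends on the spins in $\Lambda_{L_{k-1}}(x)$ satisfies
\begin{equation}\label{eq:screen}
\int\mu_V^+[\cF\mid\sigma_S]\,d\mu^+_{V'}(\sigma)\le\mu^+_{V'}[\cF]+\varepsilon_k/2.
\end{equation}

\paragraph*{The order} Where screening fails, we move sites one level earlier. Let $E_0:=\Z^d$ and, for $k\ge1$,
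\[ E_k:=S_k\cup\big\{y\in S_{k-1}:\text{some }x\in\Lambda_{L_{k-1}}(y)\text{ is not $k$-screened}\big\}. \]
Then $E_{k+1}\subset S_k\subset E_k$, and whether $y\in E_k$ is determined by $\omega^0,\dots,\omega^{k-1}$ on $\Lambda_{2L_k}(y)$. The \emph{level} of $y$ is the largest $k$ with $y\in E_k$, which is almost surely finite.

Let $\prec$ put higher levels first, with ties broken lexicographically, and let $U_y:=U^k_y$ when $y$ has level $k$. Given $\omega:=(\omega^k)_{k\ge0}$, the $U_y$ are i.i.d.\ uniform. From now on, $Y$ is the field of Section~\ref{sec:mono} for this choice of $\prec$ and $U$. It is an equivariant function of \eqref{eq:list}, has law $\mu$, and satisfies \eqref{eq:star}.

\subsection{The local guess}
Fix $j\ge1$ and a site $x$. Let $B\subset B'\subset B''$ be the boxes around $x$ of radii $L_j$, $L_{j+1}$ and $L_{j+2}$, and let $A:=S_j\cap B$. Call $x$ \emph{$j$-regular} if $x\notin A$ and $E_j\cap B=A$. In that case all of $A$ precedes all of $B\setminus A$. For $y\in B$, define the margin
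\[ g_y:=L_j^{\theta}\Big(\sum_{a,b\in A}G(y,a)G(a,b)G(b,y)\Big)^{1/2}. \]
For $j$-regular $x$, we define two configurations $\zeta^\pm$ on $B\setminus A$, in the order $\prec$, by
\[ f_y^\pm(\sigma):=H^\pm_{B,y}\big(\sigma\text{ on }A,\ \zeta^\pm\text{ on }B\setminus A\big),\qquad\zeta_y^\pm:=\sgn\big(\mu^\pm_{B''}[f_y^\pm]\pm g_y-U_y\big). \]
In words, we average over the unknown spins on $A$ and add a margin. Regularity, the functions $f_y^\pm$ and the configurations $\zeta^\pm$ are determined by the first $2j$ fields of \eqref{eq:list} on $\Lambda_{3L_j}(x)$.

By Lemma~\ref{lem:dss}, flipping the spin at $a\in A$ changes $f_y^\pm$ by at most $2G(y,a)$. So, for every value of the noise, Lemma~\ref{lem:conc} gives
\begin{equation}\label{eq:dev}
\mu^\pm_{B''}\Big[\,\big|f_y^\pm-\mu^\pm_{B''}[f_y^\pm]\big|>g_y\text{ for some }y\in B\setminus A\Big]\le2|B|\exp\big(-L_j^{2\theta}/6\big)\le\varepsilon_j/2.
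\end{equation}

The next lemma says that the guess reads a box of radius $3L_j$, yet has the accuracy of a box of radius $L_{j+2}$. It is proved in Appendix~\ref{app:guess}.

\begin{lemma}\label{lem:guess}
For all large $j$, we have $\bP[x\text{ is $j$-regular and }\zeta_x^+=\zeta_x^-]\ge1-C/L_{j+2}$.
\end{lemma}

\subsection{Certifying the guess}
We now show that the guess can be wrong only if one of finitely many rare local events occurs. Each of them concerns a single field in \eqref{eq:list}, given the fields before it.

Let $j\ge1$ and $j\le k<j+K$, and let $W$ be $\omega^k$ or $U^k$. A family of \emph{$j$-alarms for $W$} consists of the translates $\cA_{j,x}$, $x\in\Z^d$, of an event $\cA_{j,0}$ with two properties:
\begin{enumerate}
\item[(A1)] It is determined by $W$ on $\Lambda_{\min\{L_{j+2},L_{k+1}\}}$ and by the earlier fields on $\Lambda_{3L_{k+1}}$.
\item[(A2)] Its conditional probability given the earlier fields is almost surely at most $\exp(-L_j^\theta)$.
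\end{enumerate}

\begin{lemma}\label{lem:alarms}
For each $j\ge1$, one can choose a family of $j$-alarms for each of the fields $\omega^k,U^k$ with $j\le k<j+K$ so that the following holds. If $x$ is $j$-regular and none of the $j$-alarms at $x$ occurs, then $\zeta_x^-\le Y_x\le\zeta_x^+$.
\end{lemma}
\begin{proof}
We treat the upper bound; the lower bound is symmetric. Let $x$ be $j$-regular, and define an increasing set of configurations on $B''$ by
\[ \cF_j:=\big\{\sigma:f_y^+(\sigma)>\mu^+_{B''}[f_y^+]+g_y\text{ for some }y\in B\setminus A\big\}. \]
It depends only on the spins in $A$. If $Y\notin\cF_j$, then \eqref{eq:star} with $V=B$ and induction along $\prec$ give $Y\le\zeta^+$ on $B\setminus A$. So we must rule out $Y\in\cF_j$.

\emph{Passing to higher levels.} Put $V_j:=B'$, and $V_k:=B''$ for $k>j$. Let $T_k$ be the increasing map on configurations that visits the level-$k$ sites $y\in V_k$ in the order $\prec$, and replaces the spin at $y$ by $\sgn(H^+_{V_k,y}(\cdot)-U_y^k)$, evaluated at the current configuration. Define
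\[ \cF_{k+1}:=T_k^{-1}(\cF_k),\qquad p_k:=\mu^+_{B''}[\cF_k]. \]
By induction, $\cF_k$ is increasing and depends only on the spins in $E_k\cap B''$. By \eqref{eq:star} we have $T_kY\ge Y$, so $Y\in\cF_k$ implies $Y\in\cF_{k+1}$. It is therefore enough to ensure that $\cF_{j+K}$ is empty.

Write $\E_k$ for expectation over $U^k$, with the earlier fields fixed. If $k>j$ and $\sigma$ has law $\mu^+_{B''}$, then $T_k$ resamples the level-$k$ spins from their conditional law given the spins of higher level. Hence $\E_k[p_{k+1}]=p_k$.

For $k=j$, we claim that $\E_j[p_{j+1}]\le\varepsilon_j$. By \eqref{eq:dev}, $p_j\le\varepsilon_j/2$. If $x$ is $(j+1)$-screened, the claim follows from \eqref{eq:screen} with $V=B'$, $V'=B''$ and $S=E_{j+1}\cap B'$. If it is not, then $A\subset E_{j+1}$ by the definition of $E_{j+1}$. In that case $T_j$ does not alter the spins in $A$, and $p_{j+1}=p_j$.

\emph{The alarms.} Let $b_k:=\varepsilon_j\exp((k-j)(L_j^\theta+1))$. The alarm for $U^k$ is the event that $x$ is $j$-regular and that
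\[ p_k\le b_k\quad\text{and}\quad p_{k+1}>b_{k+1}, \]
either in the construction above or in its analog for the lower bound. Property (A2) follows from Markov's inequality. For (A1), note that $V_k$ has radius $\min\{L_{j+2},L_{k+1}\}$, and that the sets $E_i\cap V_k$ with $i\le k+1$ are determined by $\omega^0,\dots,\omega^k$ on $\Lambda_{3L_{k+1}}(x)$.

For $k=j+K-2$, the alarm for $\omega^k$ is the event that more than $L_j^\theta$ sites $y\in B''$ have $\omega_y^k=1$. By the choice of $K$, we have $t_{k+1}/t_k\le L_k^{-\gamma}\le L_{j+2}^{-d-1}$. Thus $|B''|t_{k+1}/t_k\le1/e$, and a union bound gives (A2). Property (A1) is clear. The alarms for the other fields $\omega^k$ are empty.

Suppose that no alarm occurs at $x$. Then $p_{j+K}\le b_{j+K}$ by induction. Also $|E_{j+K}\cap B''|\le L_j^\theta$, because $E_{j+K}\subset S_{j+K-1}$. Every assignment of at most $L_j^\theta$ spins has $\mu^+_{B''}$-probability at least $\exp(-CL_j^\theta)$, which exceeds $b_{j+K}$. So $\cF_{j+K}$ is empty.
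\end{proof}

The $j$-alarms involve the noise up to distance $L_{j+2}$ and beyond, so checking them directly would gain nothing. The next lemma generates the noise in such a way that each $j$-alarm is announced within distance $L_j$. It is proved in Appendix~\ref{app:marks}.

\begin{lemma}\label{lem:marks}
Let $W$ be $\omega^k$ or $U^k$, and let $Z$ be the collection of earlier fields. Suppose that a family $(\cA_{j,x})$ of $j$-alarms for $W$ is given for each $j\ge1$ with $k-K<j\le k$. Then there are an i.i.d.\ field $X$ independent of $Z$, an equivariant function $\widetilde W$ of $(Z,X)$, and sets of marks $\Gamma_j\subset\Z^d$ such that:
\begin{enumerate}
\item[(i)] $\widetilde W$ is independent of $Z$ and has the law of $W$.
\item[(ii)] The event $\{y\in\Gamma_j\}$ is determined by $X_y$ and has probability at most $CL_j^{-d-2}$.
\item[(iii)] Almost surely, whenever $(Z,\widetilde W)\in\cA_{j,x}$, the box $\Lambda_{L_j}(x)$ meets $\Gamma_j$.
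\item[(iv)] For each $u\ge L_{k+1}$, there is an event of probability at least $1-2e^{-\log^2u}$, determined by $X$ within distance $u\log^4u$ of the origin, on which $\widetilde W_0$ equals a function of $(Z,X)$ within that distance.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{th:upper}}
\begin{proof}
Generate the fields in \eqref{eq:list} one after another by Lemma~\ref{lem:marks}, using the alarms of Lemma~\ref{lem:alarms} and a fresh i.i.d.\ field each time. Together, these fresh fields form the input of the coding. By (i), the list \eqref{eq:list} has its original law. So $Y$ is an equivariant function of the input and has law $\mu$.

Let $j$ be large, and put $n_j:=\lfloor L_j\log^5L_j\rfloor$. Consider three events.
\begin{enumerate}
\item For each of the first $2j$ fields, the event in (iv) with $u=L_j$ holds at every site within distance $n_j/2$ of the origin.
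\item The origin is $j$-regular, and $\zeta_0^+=\zeta_0^-$.
\item For each of the $2K$ fields that carry $j$-alarms, $\Gamma_j\cap\Lambda_{L_j}=\emptyset$.
\end{enumerate}
Since $j=O(\log\log L_j)$, we have $3L_j+2jL_j\log^4L_j\le n_j/2$. On the first event, we can therefore compute the first $2j$ fields on $\Lambda_{3L_j}$ from the input on $\Lambda_{n_j}$. So the intersection of the three events is determined by the input on $\Lambda_{n_j}$, and so is the value of $\zeta_0^+$ on it.

On the third event, (iii) shows that no $j$-alarm occurs at the origin. By Lemma~\ref{lem:alarms}, $Y_0=\zeta_0^+$ almost surely on the intersection, and hence $R\le n_j$ there. By (iv), Lemma~\ref{lem:guess} and (ii),
\[ \bP[R>n_j]\le Cjn_j^de^{-\log^2L_j}+C/L_{j+2}+CL_j^{-2}\le C/L_{j+2}\le CL_{j+1}^{-1-\gamma}. \]
Since $\gamma>1/(400d)$, the right side is at most $Cn_{j+1}^{-1-1/(400d)}$. This proves the bound for $n_j\le n<n_{j+1}$, and so for all $n$.
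\end{proof}

\begin{remark}
The argument for $d=2$ in Theorem~\ref{th:lower} uses only that $s_n$ is comparable to $n^{-\Delta}$ for some $\Delta<d/2$. For $d=3$, both $s_n$ and $m_n$ are predicted to have this form with the same $\Delta$. If so, Proposition~\ref{prop:mono} is optimal up to a constant in that dimension too.
\end{remark}

\section{Conclusion}\label{sec:conc}
The critical Ising model can be coded with finite expected radius precisely when $d\ge5$. In dimensions two and four, the influence of boundary conditions gives the optimal tail exponent. In higher dimensions it does not, because the rare fluctuations that would act like a plus boundary can be announced locally. The optimal exponent for $d\ge5$ remains open, and we conjecture that it equals $d/4$.

\appendix

\section{Technical details for Section~\ref{sec:prelim}}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:conc}}
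Work first in finite volume. Put $\ell:=\sum_au_a\sigma_a$, so that $\ell+f$ and $\ell-f$ are increasing. Write $\nu_F$ for the probability measure proportional to $e^F\nu$, and let $\lambda>0$. The measures $\nu_{\pm\lambda\ell}$ are Ising measures with external fields. The FKG inequality for them shows that both $\nu$ and $\nu_{\lambda f}$ lie stochastically between $\nu_{-\lambda\ell}$ and $\nu_{\lambda\ell}$. Hence
\[ \nu_{\lambda f}[f]\le\nu_{\lambda\ell}[\ell+f]-\nu_{-\lambda\ell}[\ell],\qquad\nu_{\lambda\ell}[f]-\nu[f]\le\nu_{\lambda\ell}[\ell]-\nu[\ell]. \]
By Lemma~\ref{lem:dss}, the variance of $\ell$ under $\nu_{s\ell}$ is at most $v$ for every real $s$. So $|\nu_{\pm\lambda\ell}[\ell]-\nu[\ell]|\le\lambda v$, and the two inequalities give $\nu_{\lambda f}[f]-\nu[f]\le3\lambda v$. Integrating in $\lambda$, we get
\[ \log\nu\big[e^{\lambda(f-\nu[f])}\big]\le\tfrac32\lambda^2v. \]
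This bound passes to weak limits and also holds for $-f$. Chernoff's bound finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:dilute}}
By monotonicity, we may assume that $S$ has density exactly $t$. Delete each edge independently with probability $t'\ge t/d$, where $(1-t')^d=1-t$. Realize $S$ as the set of $x$ for which one of the edges $\{x,x+e_i\}$, $1\le i\le d$, is deleted. The event $\{y,z\notin S\}$ has probability at least $1/4$ and is independent of $G^S(y,z)$. On it, $G^S(y,z)$ is at most the two-point function $G'(y,z)$ of the edge-diluted graph. Thus $\E[G^S(y,z)]\le4\E[G'(y,z)]$.

We now use a classical concavity argument \citep{FalkG}. In finite volume, regard the two-point function as a function of $w=\tanh J_e$, where $J_e$ is the coupling of one edge. It has the form $(a_1+a_2w)/(1+a_3w)$, where $a_3\ge0$ and $a_2\ge a_1a_3$ by Griffiths' inequalities. It is therefore concave in $w\ge0$. Apply Jensen's inequality edge by edge, and let the volume grow. This bounds $\E[G'(y,z)]$ by the two-point function at the $\beta$ with $\tanh\beta=(1-t')\tanh\beta_c$. Since $\beta\le\beta_c-ct$, the lemma follows from (K3). \qed

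\section{Technical details for Section~\ref{sec:upper}}

\subsection{Proof of Lemma~\ref{lem:guess}}\label{app:guess}
Take $x=0$, and write $L=L_j$ and $t=t_j$. By \eqref{eq:unscreened}, the origin is $j$-regular and $j$-screened except with probability $t+|\Lambda_{2L}|\varepsilon_j\le C/L_{j+2}$. Fix an $\omega$ for which it is both.

\paragraph*{Comparison with an exact sample} By induction along $\prec$, we have $\zeta^-\le\zeta^+$. Replacing $U$ by $-U$ shows that $\zeta^-$ has the conditional law of $-\zeta^+$. Hence
\[ \bP[\zeta_0^+\ne\zeta_0^-\mid\omega]=\E[\zeta_0^+\mid\omega]. \]
Draw $\eta$ from $\mu^+_{B''}$, independently of $U$. Let $w=\eta$ on $A$, and define $w$ on $B\setminus A$, in the order $\prec$, by
\[ w_y:=\sgn\big(H^+_{B,y}(w)+2g_y-U_y\big). \]
By \eqref{eq:dev}, except with probability $\varepsilon_j/2$ we have $\mu^+_{B''}[f_y^+]\le f_y^+(\eta)+g_y$ for all $y$. In that case $\zeta^+\le w$ by induction. So $\E[\zeta_0^+\mid\omega]\le\E[w_0\mid\omega]+\varepsilon_j$.

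Now follow the mean of $\sigma_0$ under $\mu_B^+$, conditioned on the values of $w$ assigned so far. It ends at $w_0$. At the start, its expectation is at most $m_{L_{j+2}}+\varepsilon_j$, by \eqref{eq:screen} applied to $\{\sigma_0=+1\}$. Without the margins it would be a martingale, and the margin raises the probability of $w_y=+1$ by at most $g_y$.

A site $y\in B\setminus A$ lies in $S_i\setminus S_{i+1}$ for some $i<j$. Its level is at most $i+1$, so all of $S_{i+2}$ precedes it. By Lemma~\ref{lem:dss}, the two values of $w_y$ lead to conditional means that differ by at most $2G^{S_{i+2}}(0,y)$. (This is trivial if $y=0$ or $0\prec y$.) Therefore
\begin{equation}\label{eq:hybrid}
\bP[\zeta_0^+\ne\zeta_0^-\mid\omega]\le m_{L_{j+2}}+2\varepsilon_j+2D,\qquad D:=\sum_{i=0}^{j-1}\ \sum_{y\in(B\cap S_i)\setminus S_j}g_y\,G^{S_{i+2}}(0,y).
\end{equation}
It remains to bound the unconditional mean of $D\ge0$.

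\paragraph*{The size of the margins} Since $G$ is positive semidefinite, $g_y/L^\theta$ is a seminorm of the vector $(G(y,a)\mathbf 1\{a\in A\})_a$. Split this vector at distance $\varrho:=t^{-1/d}$ from $y$. As $G\le1$, the near part has seminorm at most the sum of its entries, whose mean is at most $Ct\varrho^2$ by (K2). The matrix $G$ restricted to $B$ has row sums, and hence operator norm, at most $CL^2$. So the squared seminorm of the far part has mean at most
\[ (t+Ct^2L^2)\sum_{|a-y|>\varrho}G(y,a)^2\le CL^{1/20}\,t\varrho^{4-d}. \]
Since $1-2/d\ge3/5$, we conclude that
\[ \E[g_y]\le CL^{\theta+1/40}\,t^{1-2/d}\le CL^{-1.135}. \]

\paragraph*{Summing over levels} Condition on $S_j$, which fixes the margins. A site $y\notin S_j$ then belongs to $S_i$ with probability at most $t_i$, independently of $G^{S_{i+2}}(0,y)$.

If $i\le j-3$, the set $S_{i+2}$ contains sites independently with conditional probability at least $t_{i+2}/2$. By Lemma~\ref{lem:dilute}, the $i$-th term of $D$ has mean at most $C(t_i/t_{i+2})\max_y\E[g_y]$. Here $t_i/t_{i+2}\le CL^{5\gamma}$.

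If $i\ge j-2$, we use $G^{S_{i+2}}\le G$ and (K2). The $i$-th term then has mean at most $Ct_{j-2}L^2\max_y\E[g_y]$. Since $\gamma\le1/1500$, we have $t_{j-2}L^2\le CL^{0.055}$.

As $j=O(\log\log L)$, these bounds give $\E[D]\le CL^{-1.08}\le C/L_{j+2}$. The lemma follows from \eqref{eq:hybrid} and (K4). \qed

\subsection{Proof of Lemma~\ref{lem:marks}}\label{app:marks}
Put $r:=L_{k+1}$ and $r_j:=\min\{L_{j+2},r\}$. The index $j$ takes at most $K$ values, and $r\le L_j^C$ for each of them. We split $\Z^d$ into cells, so that each alarm involves boundedly many cells, and then sample one cell at a time.

\paragraph*{Cells and marks} The input $X_y$ consists of independent components: a time $\tau_y$ that is uniform on $[0,1]$, an auxiliary uniform variable, and, for each $j$ and each color $i\le20^d$, a mark of type $(j,i)$ that is present with probability $L_j^{-d-2}$. Let $\Gamma_j$ be the set of sites with a mark of type $(j,i)$ for some $i$. This gives (ii).

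A \emph{chain} is a sequence of sites with decreasing times and with steps of length at most $10r$. The expected number of chains of $n$ sites that start in $\Lambda_{2r}$ and have all times at most $s$ is bounded by
\begin{equation}\label{eq:chains}
\big((21r)^ds\big)^n/n!.
\end{equation}
So, almost surely, only finitely many sites can be reached by chains from any given site. This makes the following recursions in time well defined.

A site $z$ is a \emph{center} if no earlier center lies within distance $r$ of it. Its color is the least one not used by an earlier center within distance $10r$. Its \emph{cell} is the set of $y$ for which $z$ is the earliest center in $\Lambda_{2r}(y)$. Every site is within distance $r$ of a center, so the cells partition $\Z^d$. Centers are more than $r$ apart, so $20^d$ colors suffice, and any box $\Lambda_{3r}(x)$ contains at most $Q:=6^d$ centers. Only the cells of these centers can meet $\Lambda_r(x)$.

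\paragraph*{Jumps} Fix $Z$ and the times. Let $z$ be a center, and suppose that the values in the earlier cells have been chosen. For $x\in\Lambda_{3r}(z)$, let $\pi$ be the probability of $\cA_{j,x}$ when all remaining values are drawn from the product law of $W$. Let $\pi'$ be the same probability once the values in the cell of $z$ are also fixed. Let $n<Q$ be the number of centers in $\Lambda_{3r}(x)$ that are earlier than $z$. With $\alpha_j:=\exp(-L_j^\theta/(Q+1))$, say that $(j,x)$ \emph{jumps at $z$} if
\[ \pi\le\alpha_j^{Q+1-n}\quad\text{and}\quad\pi'>\alpha_j^{Q-n}. \]
Let $P$ be the product law on the cell of $z$. By Markov's inequality, a jump has $P$-probability at most $\alpha_j$.

Before any cell is sampled, the probability of $\cA_{j,x}$ is at most $\alpha_j^{Q+1}$, by (A2). If $(j,x)$ never jumps, this probability ends at a value of at most $\alpha_j<1$, and the alarm does not occur. To prove (iii), it is thus enough to ensure that every jump is accompanied by a nearby mark.

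\paragraph*{Sampling one cell} The \emph{$j$-tiles} are the boxes $\Lambda_{r_j}(z+(2r_j+1)w)$, $w\in\Z^d$, that meet $\Lambda_{3r}(z)$. They lie in $\Lambda_{5r}(z)$, and we regard tiles with different $j$ as distinct. The \emph{test sites} of a $j$-tile are its sites that are congruent to its midpoint modulo $L_j$. Every site of the tile is within distance $L_j$ of a test site. Since $d(2\gamma+\gamma^2)<0.007$, the number of test sites is between $L_j^\gamma$ and $L_j^{0.007}$.

Call a $j$-tile \emph{open} if all its test sites carry a mark of type $(j,i)$, where $i$ is the color of $z$. Tiles are open independently, and the probability $q_T$ that a $j$-tile $T$ is open satisfies
\[ 2\exp(-L_j^{0.008})\le q_T\le\exp(-L_j^\gamma). \]
There are at most $L_j^C$ tiles for each $j$, so $\sum_Tq_T\le1/2$. Let $\cO$ be the set of open tiles.

Let $\cJ$ be the set of tiles $T$ such that $T$ is a $j$-tile and $(j,x)$ jumps at $z$ for some $x\in T$. It is a function of the values in the cell. Under $P$, a $j$-tile belongs to $\cJ$ with probability at most $|\Lambda_{r_j}|\alpha_j$. By (A1), these events are independent for $j$-tiles whose indices $w$ have the same parities.

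Let $J$ be a nonempty set of tiles, and let $J_j$ be its set of $j$-tiles. For each $j$, the largest parity class gives $P[J\subset\cJ]\le(|\Lambda_{r_j}|\alpha_j)^{|J_j|/2^d}$. Take the geometric mean of these bounds. Since $\theta>0.008$, we get
\begin{equation}\label{eq:dominate}
P[\cJ=J]\le\prod_j\big(|\Lambda_{r_j}|\alpha_j\big)^{|J_j|/(2^dK)}\le\prod_{T\in J}\frac{q_T}2\le\bP[\cO=J].
\end{equation}
The last step uses $\prod_T(1-q_T)\ge1/2$.

We now sample $\widetilde W$ on the cell, using the auxiliary variable at $z$. If $\cO=J\ne\emptyset$, then with probability $P[\cJ=J]/\bP[\cO=J]$ we draw from $P[\,\cdot\mid\cJ=J]$. In all remaining cases we draw from $P[\,\cdot\mid\cJ=\emptyset]$. By \eqref{eq:dominate} this rule is well defined. It produces the law $P$, and it always gives $\cJ\subset\cO$. This proves (iii).

The step at $z$ uses only the marks of its own color in $\Lambda_{5r}(z)$, and centers of the same color are more than $10r$ apart. So different steps use disjoint sets of marks and different auxiliary variables. Given $Z$ and the times, each cell therefore has the product law conditionally on any finite collection of earlier steps. This proves (i). The construction commutes with translations.

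\paragraph*{Locality} The step at $z$ depends only on $(Z,X)$ in $\Lambda_{10r}(z)$ and on the steps at earlier sites of that box. Given $u\ge r$, put $s:=\min\{1,r^{-d}\log^2u\}$ and $n:=\lceil\log^3u\rceil$. Consider the event that some site of $\Lambda_r$ has time at most $s$, and that no chain of $n$ sites with times at most $s$ starts in $\Lambda_{2r}$. By \eqref{eq:chains}, it fails with probability at most
\[ e^{-\log^2u}+\big(21^de\log^2u/n\big)^n\le2e^{-\log^2u}. \]
A site with time at most $s$ is either a center or within distance $r$ of an earlier center. So, on this event, the origin belongs to the cell of a center in $\Lambda_{2r}$ with time at most $s$. The event, and the value of $\widetilde W_0$ on it, are then determined within distance $2r+10rn\le u\log^4u$. This proves (iv). \qed

\end{document}
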